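\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[A nonlinear multiplier theorem]{A multiplier theorem for the nonlinear Fourier transform and oscillatory Riemann--Hilbert problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the nonlinear operators obtained by multiplying the reflection coefficient of the defocusing AKNS system by a unimodular symbol and solving the resulting Riemann--Hilbert problem. For Mikhlin symbols of bounded winding, we show that such an operator agrees pointwise with a truncation of the corresponding linear singular integral, up to the Hardy--Littlewood maximal function of the potential. No smallness is assumed, and the constants do not depend on the potential. This gives nonlinear versions of the theorems of M.~Riesz, Kolmogorov and Mikhlin, estimates with $A_p$ weights, and a Carleson--Hunt inequality for the inverse scattering transform. The winding condition has no counterpart in the linear theory. For Mikhlin symbols which are continuous at the origin, it is shown to be necessary and sufficient for boundedness on $L^p$, $p\neq 2$. The main tool is a comparison principle for Riemann--Hilbert problems.
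\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the size of a function whose nonlinear Fourier transform has been multiplied by an oscillating factor $e^{i\phi}$. Every flow of the Ablowitz--Kaup--Newell--Segur (AKNS) hierarchy acts in this way. We begin by recalling the setting and what is known about it.

We write $\hat f(\xi)=\int e^{-ix\xi}f(x)\,dx$, we denote by $m(D)$ the linear Fourier multiplier with symbol $m$, and we let $H^p_\pm$ be the Hardy spaces of the upper and lower half planes. Let
\[ \cR:=\{r\in L^2(\R):\ \|r\|_\infty<1\}. \]
For $r\in\cR$ and $x\in\R$ there is a unique $2\times2$ matrix function $M(x,z)$, holomorphic in $z\in\C\setminus\R$, whose boundary values solve the Riemann--Hilbert problem (RHP)
\begin{equation}\label{rhp}
M_\pm-I\in H^2_\pm,\qquad M_+=M_-v,\qquad
v:=\begin{pmatrix}1-|r(\xi)|^2& r(\xi)e^{ix\xi}\\ -\overline{r(\xi)}e^{-ix\xi}&1\end{pmatrix}.
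\end{equation}
The inverse nonlinear Fourier transform of $r$ is
\begin{equation}\label{defQ}
Q[r](x):=\frac1{2\pi}\int e^{ix\xi}\,r(\xi)\,(M_-)_{11}(x,\xi)\,d\xi ,
\end{equation}
understood as the inverse Fourier transform of $r$ plus an absolutely convergent integral. One calls $q=Q[r]$ the potential and $r$ its reflection coefficient. We will use the following theorem of Beals and Coifman \cite{bc}, in the normalization of \cite[\S1]{dz2003}. The map $Q$ is a bijection from the Schwartz functions in $\cR$ onto the Schwartz class. For such $r$ and for $z\notin\R$, the function $M(\cdot,z)$ is bounded and
\begin{equation}\label{zs}
\partial_xM=iz[\sigma,M]+\begin{pmatrix}0&q\\ \bar q&0\end{pmatrix}M,\qquad \sigma:=\diag(\tfrac12,-\tfrac12).
\end{equation}

Given a real phase $\phi$, we compare the two potentials
\[ q:=Q[r]\qquad\text{and}\qquad q_\phi:=Q[e^{i\phi}r]. \]
The linearization of $q\mapsto q_\phi$ at zero is $e^{i\phi(D)}$. For $\phi=-t\xi^2$ this map is the flow of the defocusing cubic Schr\"odinger equation, and for any other $\phi$ it commutes with that flow. The nonlinear Plancherel identity $2\pi\|q\|_2^2=-\int\log(1-|r|^2)$ shows that the $L^2$ norm is preserved. Beyond this identity, the available estimates come from three directions:
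\begin{itemize}
\item Zhou \cite{zhou} proved that $Q$ preserves weighted $L^2$ Sobolev classes. For oscillating data, the steepest descent method of Deift and Zhou \cite{dz1993,dz2003} gives asymptotics, as well as $L^p$ bounds in the spectral variable \cite{dz2002}. The constants depend on $(1-\|r\|_\infty)^{-1}$ and on the regularity of $r$.
\item Phases which are not analytic were treated by McLaughlin and Miller \cite{mm} through $\db$ problems, and by Varzugin \cite{varzugin} and Do \cite{do} through real-variable arguments. Do and Gressman \cite{dg} proved uniform $L^p$ estimates, for all $1<p<\infty$ and for phases as rough as $C^{1,\alpha}$, for the linear Cauchy projections on which the real-variable method rests.
\item Flows generated by analytic phases can be built directly from the Lax operator or its Weyl functions, with no decay assumed of the potential. See Ong and Remling \cite{or} for the Toda hierarchy and Kotani, Wang, Xu and Zhang \cite{kwxz} for AKNS. The bounds in \cite{kwxz} come from a compactness argument and involve several derivatives of $q$.
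\end{itemize}

Nonlinear Fourier analysis \cite{tt,mtt} asks for more, namely for the classical inequalities themselves, with constants independent of the potential. This program has concentrated on the Hausdorff--Young and Carleson inequalities for the direct transform $q\mapsto r$; see \cite{ck,mtt} and the recent positive and negative results in \cite{suragan,polt,denisov}. Our aim is to carry it out for singular integrals, that is, to prove $\|q_\phi\|_p\le C\|q\|_p$ for the full solution of the RHP. We know of no earlier estimate of this kind with $p\ne2$ and a discontinuous symbol. The difficulty is that $1-\|r\|_\infty$ may be exponentially small in $\|q\|_1$, so the usual bounds for the solution operator of \eqref{rhp} are of no use.

In what follows, $X\lesssim Y$ means $X\le CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. The constant $C$ may depend on the H\"older exponent $\alpha$ below and on any subscripts, but never on $r$ or $q$. The centered Hardy--Littlewood maximal operator is denoted by $\cM$.

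The simplest case of our results concerns the nonlinear Hilbert transform.

\begin{theorem}\label{t.hilbert}
Let $r\in\cR$, $q=Q[r]$ and $\tilde q=Q[-i\sgn(\xi)\,r]$. Then for $1<p<\infty$,
\[ \|\tilde q\|_p\approx_p\|q\|_p,\qquad \|\tilde q\|_{L^{1,\infty}}\lesssim\|q\|_1,\qquad |\tilde q(x)|\lesssim\frac1{\dist(x,\supp q)}\quad\text{a.e.} \]
If moreover $r\in L^1$, then
\begin{equation}\label{carleson}
\Big\|\sup_{N\in\R}\big|Q[\sgn(\xi-N)\,r]\big|\Big\|_p\lesssim_p\|q\|_p .
\end{equation}
\end{theorem}

The first two estimates correspond to the theorems of M.~Riesz and Kolmogorov. Inequality \eqref{carleson} corresponds to the Carleson--Hunt theorem. It concerns the inverse transform and is distinct from the maximal problem of \cite{mtt}. The third estimate has no linear analogue, since the size of $q$ does not appear in it.

We now describe the general setup. Fix $\alpha\in(0,1]$ and let $A\ge1$.
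\begin{itemize}
\item A real $\phi\in C^1(\R\setminus\{0\})$ is a \emph{Mikhlin phase} with constant $A$ if
\begin{equation}\label{mikhlin}
|\phi'(\xi)|\le\frac A{|\xi|},\qquad |\phi'(\xi)-\phi'(\eta)|\le\frac{A|\xi-\eta|^\alpha}{|\xi|^{1+\alpha}}\quad\text{for }|\xi-\eta|\le\frac{|\xi|}2 .
\end{equation}
\item It has \emph{winding at most $A$} if
\begin{equation}\label{winding}
|\phi(\xi)-\phi(-\xi)|\le A\qquad\forall\,\xi>0 .
\end{equation}
\item A length $\ell>0$ is \emph{admissible} for $q$ at $x$ if
\begin{equation}\label{admissible}
\int_{x-h}^{x+h}|q|\le\frac h\ell\qquad\forall\,h\in(0,\ell].
\end{equation}
\end{itemize}
Bounded Mikhlin phases have bounded winding, and so does $\log|\xi|$. The length $\ell=(2\cM q(x))^{-1}$ is admissible at $x$, and so is $\dist(x,\supp q)$. Finally, define the truncated linear operators
\[ T_\ell q(x):=e^{i\phi(D)}\big(q\,\ind_{(x-\ell,x+\ell)}\big)(x),\qquad T_*q:=\sup_{\ell>0}|T_\ell q| . \]

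\begin{theorem}\label{t.pointwise}
Assume \eqref{mikhlin} and \eqref{winding}, and let $r\in\cR$. Then for almost every $x$ and every $\ell$ which is admissible for $q$ at $x$,
\begin{equation}\label{main}
|q_\phi(x)-T_\ell q(x)|\lesssim\frac{A^3}\ell .
\end{equation}
In particular, $|q_\phi|\le T_*q+CA^3\cM q$ almost everywhere.
\end{theorem}

\begin{theorem}\label{t.norm}
Assume \eqref{mikhlin} and \eqref{winding}, and let $r\in\cR$. Then for $1<p<\infty$ and any Muckenhoupt weight $w\in A_p$,
\[ A^{-3}\|q\|_{L^p(w)}\lesssim_{p,w}\|q_\phi\|_{L^p(w)}\lesssim_{p,w}A^3\|q\|_{L^p(w)} . \]
Also $\|q_\phi\|_{L^{1,\infty}}\lesssim A^3\|q\|_1$.
\end{theorem}

Condition \eqref{admissible} says nothing about $q$ outside $(x-\ell,x+\ell)$. Thus Theorem~\ref{t.pointwise} is an interior estimate: the potential outside this interval, however large, can change $q_\phi(x)$ only by $O(A^3/\ell)$. Applied to $t\phi$, Theorem~\ref{t.norm} bounds the $L^p$ growth of the flow with dispersion relation $\phi$ by $(1+|t|)^3$, uniformly over all data. We do not claim that the exponent $3$ is optimal.

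It remains to discuss the role of \eqref{winding}. The linear Mikhlin theorem needs only \eqref{mikhlin}. Its literal nonlinear analogue is false, and \eqref{winding} is exactly what is missing.

\begin{theorem}\label{t.necessary}
Let $1<p<\infty$ with $p\ne2$. Let $\phi$ be a Mikhlin phase such that $\phi(\xi)-\phi(-\xi)$ is bounded on $(0,1)$. Then $\|q_\phi\|_p\lesssim_{\phi,p}\|q\|_p$ for all Schwartz $q$ if and only if $\phi(\xi)-\phi(-\xi)$ is bounded on $(0,\infty)$.
\end{theorem}

For example, $(1+\xi^2)^{i/2}$ is a nonlinear multiplier of $L^p$ for all $1<p<\infty$, while $(\xi+\sqrt{1+\xi^2})^{i}$ is one only for $p=2$. Theorem~\ref{t.necessary} covers every unimodular symbol in the class $S^0_{1,0}$. We leave open the case of winding which is unbounded at the origin.

The paper is organized as follows. Section~\ref{s.rhp} proves a comparison principle (Lemma~\ref{l.compare}), which is the main new ingredient, together with local bounds for Weyl functions. The comparison principle says that the residue of the RHP is monotone in the harmonic conjugate of the phase. Section~\ref{s.proofs} proves Theorems~\ref{t.pointwise} and \ref{t.norm} and deduces Theorem~\ref{t.hilbert}. Phases which are smooth at low frequencies are handled by a $\db$ problem (Section~\ref{ss.dbar}), and a general phase is then trapped between two of these (Section~\ref{ss.decomp}). Section~\ref{s.necessary} proves Theorem~\ref{t.necessary}. Section~\ref{s.appendix} records the facts we need about the linear operators $T_\ell$.

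\section{Riemann--Hilbert considerations}\label{s.rhp}

\subsection{Solvability and a comparison principle}

Let $\sigma_3:=2\sigma$ and $\sigma_1:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The point $x$ is fixed in this subsection and is omitted from the notation. We use repeatedly that a function holomorphic off $\R$ with boundary values in $H^1_\pm+H^2_\pm$ is the Cauchy integral of its jump. The first lemma is standard (compare \cite[\S2]{dz2003}). Its constants will only be used qualitatively.

\begin{lemma}\label{l.basic}
For $r\in\cR$ the problem \eqref{rhp} has a unique solution, and the following hold.
\begin{enumerate}
\item $\|M_\pm-I\|_2\lesssim\|r\|_2/(1-\|r\|_\infty^2)$. If $r_n\to r$ in $L^2$ and $\sup_n\|r_n\|_\infty<1$, then the corresponding $M_\pm-I$ converge in $L^2$.
\item $\det M=1$ and $M(z)=\sigma_1\overline{M(\bar z)}\sigma_1$. Consequently $M_-^{-1}=\sigma_3M_+^*\sigma_3$.
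\item If $r'\in L^2\cap L^\infty$, then $M$ is continuous on each closed half plane and tends to $I$ uniformly at infinity.
\item If $r\in L^1$, then as $z\to\infty$ nontangentially,
\[ M(z)=I+\frac{iR}z+o(|z|^{-1}),\qquad R:=\frac1{2\pi}\int M_-(v-I)\,d\xi . \]
Here $R_{12}=Q[r]$, and $E[r]:=R_{11}$ is real.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $H^2_-$ and write $M_-=I+u$. Then \eqref{rhp} is equivalent to $\Pi(uv)=-\Pi(v-I)$ with $u\in H^2_-$. Since $\frac12(v+v^*)=\diag(1-|r|^2,1)$, the Lax--Milgram lemma shows that $u\mapsto\Pi(uv)$ has an inverse of norm at most $(1-\|r\|^2_\infty)^{-1}$. For a second jump matrix $\tilde v$ we have
\[ \Pi\big((\tilde u-u)\tilde v\big)=-\Pi\big((I+u)(\tilde v-v)\big). \]
This gives (1) by dominated convergence. Taking for $\tilde v$ a translate of $v$, we see that under the hypothesis of (3) the functions $M_\pm-I$ have a derivative in $L^2$. Their Fourier transforms are then integrable, and (3) follows.

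The function $\det M-1$ has no jump, so it vanishes. Since $\sigma_1\bar v\sigma_1=v^{-1}$, the symmetry in (2) follows from uniqueness. The expansion in (4) follows from the Cauchy representation of $M-I$. Finally, (2) gives $R_{22}=-R_{11}$ and $R_{11}=-\overline{R_{22}}$.
\end{proof}

Uniqueness also gives the usual symmetries. For $a,N\in\R$, $\lambda>0$ and $|c|=1$,
\begin{equation}\label{symm}
\begin{gathered}
Q[ce^{ia\xi}r](x)=c\,Q[r](x+a),\qquad Q[r(\cdot/\lambda)](x)=\lambda Q[r](\lambda x),\\
Q[r(\cdot-N)](x)=e^{iNx}Q[r](x).
\end{gathered}
\end{equation}
The function $E[r]$ transforms like $Q[r]$ under translations and dilations. For Schwartz $r$ one has $E[r](x)=-\int_{-\infty}^x|q|^2$. We will not need this, but it shows that $E[e^{i\psi}r]-E[r]$ is the mass which the multiplier $e^{i\psi}$ carries across the point $x$. The next lemma says that, for a large cone of phases, this flux controls the change in the potential.

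\begin{lemma}[Comparison principle]\label{l.compare}
Let $r\in\cR\cap L^1$. Let $\theta$ and $\psi$ be real functions such that $\theta+i\psi\in H^2_+$, $\theta\in L^1$ and $\theta\ge0$. Then at every $x$,
\begin{equation}\label{compare}
\big|Q[e^{i\psi}r]-Q[r]\big|\le E[e^{i\psi}r]-E[r]+\frac1{2\pi}\int\theta .
\end{equation}
\end{lemma}

\begin{proof}
Replacing $\theta+i\psi$ by its values on the line $\R+i\epsilon$ preserves the sign and the integral of $\theta$. Both sides of \eqref{compare} converge as $\epsilon\to0$, by Lemma~\ref{l.basic} and dominated convergence. We may therefore assume that $\theta+i\psi$ is also in $H^\infty_+$.

Let $M$ and $\tilde M$ correspond to two elements of $\cR\cap L^1$. The jump of $\tilde MM^{-1}$ is $\tilde M_-(\tilde v-v)M_+^{-1}$, which is integrable. Comparing expansions at infinity gives
\[ \tilde R-R=\frac1{2\pi}\int\tilde M_-(\tilde v-v)M_+^{-1}\,d\xi . \]
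Apply this to the family $e^{it\psi}r$, $0\le t\le1$. Its jump matrix is differentiable in $L^1\cap L^\infty$, with $\partial_tv=i\psi[\sigma,v]$. Put
\begin{equation}\label{defS}
S:=M\sigma M^{-1}.
\end{equation}
Since $M_-[\sigma,v]M_+^{-1}=S_--S_+$, we find that $R$ is $C^1$ in $t$ and
\[ \partial_tR=\frac1{2\pi}\int i\psi\,(S_--S_+)\,d\xi . \]
Now $S_\pm-\sigma\in H^1_\pm+H^2_\pm$. Hence $(\theta\pm i\psi)(S_\pm-\sigma)$ lies in $H^1_\pm$ and has integral zero. This lets us trade $\psi$ for $\theta$:
\[ \partial_tR=\frac1{2\pi}\int\theta\,(S_++S_--\sigma_3)\,d\xi . \]
By the jump relation and Lemma~\ref{l.basic}(2),
\[ S_++S_-=M_+(\sigma v^{-1}+v^{-1}\sigma)M_-^{-1}=G\sigma_3,\qquad G:=M_+\diag(1,1-|r|^2)M_+^* . \]
The matrix $G$ is positive definite, and $G_{11}=G_{22}$ because $S$ is traceless. Therefore $|G_{12}|\le G_{11}$, and
\[ |\partial_tR_{12}|\le\frac1{2\pi}\int\theta\,G_{11}=\partial_tR_{11}+\frac1{2\pi}\int\theta . \]
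Integrating over $0\le t\le1$ proves \eqref{compare}.
\end{proof}

Up to normalization, $S$ is the diagonal Green's function of \eqref{zs} and $G$ is its spectral density. It is well known that the diagonal Green's function generates commuting flows, see \cite{hkv}, and that such flows multiply the spectral measure by a weight, see \cite{dlt}. The point of Lemma~\ref{l.compare} is that the positivity of $G$ can be integrated along the flow without any upper bound on $G$.

\subsection{Concerning Weyl functions and admissible lengths}

Fix a smooth function $\chi:\R\to[0,1]$ which is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. When $x$ and $\ell$ are given, we write $q^\ell(s):=\chi((s-x)/\ell)q(s)$.

\begin{lemma}\label{l.weyl}
Let $r\in\cR$ be Schwartz and let $\ell$ be admissible for $q$ at $x=0$. Define $S$ by \eqref{defS} at $x=0$, and let
\[ \mu(z):=\frac1{2\pi i}\int\frac{\widehat{q^\ell}(\xi)}{\xi-z}\,d\xi . \]
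Then for $z=\xi+iy$ with $y\ne0$,
\begin{equation}\label{weyl}
|\mu|+|S-\sigma|\lesssim\frac1{\ell|y|},\qquad |S_{11}-\tfrac12|+|S_{12}+\mu|\lesssim\frac1{\ell|y|\,(1+\ell|y|)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $(\Psi_1,\Psi_2)$ be the second column of $M(s,z)e^{isz\sigma}$. By \eqref{zs},
\[ \partial_s(|\Psi_2|^2-|\Psi_1|^2)=y(|\Psi_1|^2+|\Psi_2|^2). \]
This column tends to zero as $s\to-\infty$ when $y>0$, and as $s\to+\infty$ when $y<0$. In both cases it follows that the Weyl function $g:=M_{12}/M_{22}$ satisfies
\begin{equation}\label{riccati}
|g|<1,\qquad \partial_sg=izg+q-\bar qg^2 .
\end{equation}
By symmetry, $f:=M_{21}/M_{11}$ equals $\overline{g(s,\bar z)}$. A direct computation gives
\begin{equation}\label{Sfg}
S-\sigma=\frac1{1-fg}\begin{pmatrix}fg&-g\\ f&-fg\end{pmatrix}.
\end{equation}

Let $y>0$. For $-\ell\le s\le0$ we have
\begin{equation}\label{duhamel}
g(s)=e^{iz(s+\ell)}g(-\ell)+\int_{-\ell}^se^{iz(s-t)}(q-\bar qg^2)(t)\,dt .
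\end{equation}
By \eqref{admissible},
\[ \int_{-\ell}^se^{-y(s-t)}|q(t)|\,dt\le\int_0^\infty ye^{-yh}\,\frac{|s|+h}\ell\,dh=\frac{1+y|s|}{\ell y}. \]
The right side also bounds $e^{-y(\ell-|s|)}$, because $(1+y(\ell-|s|))(1+y|s|)\ge\ell y$. Thus
\begin{equation}\label{gbound}
|g(s)|\le\frac{3(1+y|s|)}{\ell y}.
\end{equation}
Since $\mu(z)=\int_{-\infty}^0e^{-izt}q^\ell(t)\,dt$, we also have $|\mu|\le(\ell y)^{-1}$. Inserting \eqref{gbound} into \eqref{duhamel} and using $|g|^2\le|g|$ gives
\[ |g(0)-\mu|\lesssim e^{-\ell y/2}+\frac1{\ell y}\int_{-\ell}^0e^{-y|t|/2}|q(t)|\,dt\lesssim\frac1{(\ell y)^2}. \]
For $y<0$ we integrate \eqref{riccati} from $s=\ell$ instead and use $\mu(z)=-\int_0^\infty e^{-izt}q^\ell(t)\,dt$. The same bounds follow with $|y|$ in place of $y$.

If $\ell|y|\ge6$, then $|f|,|g|\le3/(\ell|y|)\le\frac12$ at $s=0$, and \eqref{weyl} follows from \eqref{Sfg}. If $\ell|y|<6$, we apply the Schwarz--Pick lemma to $g(0,\cdot)$ at the points $z$ and $\xi+6i\sgn(y)/\ell$. It gives $(1+|g|)/(1-|g|)\le18/(\ell|y|)$ at $z$. Hence $|1-fg|\gtrsim\ell|y|$, and \eqref{weyl} follows again.
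\end{proof}

\section{Proofs of Theorems \ref{t.pointwise} and \ref{t.norm}}\label{s.proofs}

Condition \eqref{mikhlin} becomes weaker as $\alpha$ decreases, so we assume from now on that $\alpha\le\frac14$.

\subsection{Phases which are smooth at low frequencies}\label{ss.dbar}

The next lemma uses a nonanalytic extension of the phase, as in McLaughlin and Miller \cite{mm}. It is applied to the quotient of two solutions, so that only the Weyl functions of the original potential enter. For analytic phases the latter feature is also present in \cite{kwxz}. No winding condition is needed at this stage.

\begin{lemma}\label{l.dbar}
There is $K=K(\alpha)\ge1$ with the following property. Let $A\ge1$, $\Lambda>0$ and $d(\xi):=\Lambda+|\xi|$. Let $\phi\in C^1(\R)$ be real with
\begin{equation}\label{regular}
|\phi'(\xi)|\le\frac A{d(\xi)},\qquad|\phi'(\xi)-\phi'(\eta)|\le\frac{A|\xi-\eta|^\alpha}{d(\xi)^{1+\alpha}}\quad\text{for }|\xi-\eta|\le\frac{d(\xi)}2 .
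\end{equation}
If $r\in\cR$ is Schwartz, $\ell$ is admissible for $q$ at $x$, and $\ell\Lambda\ge KA^2$, then
\[ \big|Q[e^{i\phi}r](x)-e^{i\phi(D)}q^\ell(x)\big|+\big|E[e^{i\phi}r](x)-E[r](x)\big|\lesssim\frac{A^2}\ell . \]
\end{lemma}

\begin{proof}
By \eqref{symm} we may take $x=0$ and $\Lambda=1$. Put $\delta:=A^2/\ell\le1/K$, and note that $\ell\ge1$. We write $z=\xi+iy$ throughout.

\emph{Extension of the phase.} Let $\tau(z)$ be the point of $[-\frac{d(\xi)}{2A},\frac{d(\xi)}{2A}]$ nearest to $y$, and set
\[ \Phi(z):=\phi(\xi)+i\big(\phi(\xi+\tau(z))-\phi(\xi)\big). \]
This function is Lipschitz, equals $\phi$ on $\R$, and satisfies $|\operatorname{Im}\Phi|\le1$. Where $|y|<d/(2A)$ we have $2\db\Phi=(i-1)(\phi'(\xi+y)-\phi'(\xi))$. Elsewhere $|\db\Phi|\lesssim A/d\lesssim(A/d)(A|y|/d)^\alpha$. In both cases
\begin{equation}\label{dbarPhi}
|\db\Phi|\lesssim A^2|y|\,\rho,\qquad\rho(z):=|y|^{\alpha-1}(1+|\xi|)^{-1-\alpha}.
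\end{equation}

\emph{The solid Cauchy transform.} With $d\mathcal A$ denoting area measure, let
\[ \cK F(z):=\frac1\pi\int\frac{F(\zeta)}{z-\zeta}\,d\mathcal A(\zeta),\qquad\rho^*(z):=\int\frac{\rho(\zeta)}{|z-\zeta|}\,d\mathcal A(\zeta). \]
For $a>0$, rearrangement and scaling give
\[ \int\frac{|y'|^{\alpha-1}\,dy'}{a+|y-y'|}\lesssim a^{\alpha-1},\qquad\iint\frac{|y|^{\alpha-1}|y'|^{\alpha-1}}{a+|y-y'|}\,dy\,dy'=C\int\frac{|t|^{2\alpha-1}\,dt}{a+|t|}\lesssim a^{2\alpha-1}. \]
We take $a=|\xi-\xi'|$ and use that $(1+|\xi|)^{-1-\alpha}\in L^1\cap L^\infty$. It follows that
\begin{equation}\label{rho}
\rho^*\lesssim1,\qquad\lim_{\xi\to\infty}\rho^*(z)=0,\qquad\int\Big(\rho\rho^*+\frac\rho{1+|y|}\Big)\,d\mathcal A\lesssim1 .
\end{equation}
We will use two consequences.
\begin{itemize}
\item[(a)] If $U$ is continuous on $\C$, tends to $0$ at infinity, and $\db U=O(\rho)$, then $U=\cK\db U$. Indeed, the difference is bounded and entire, and it tends to $0$ as $\xi\to\infty$.
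\item[(b)] If in addition $\db U\in L^1$ and $U=c/z+o(|z|^{-1})$ nontangentially, then $|c|\lesssim\|\db U\|_1$. Indeed, by Fubini's theorem the average of $|\cK\db U|$ over the disc $|z-2iL|<L$ is $O(\|\db U\|_1/L)$, and we let $L\to\infty$.
\end{itemize}

\emph{The $\db$ problem.} Let $M$ and $\tilde M$ solve \eqref{rhp} for $r$ and $e^{i\phi}r$. Their jumps are related by $\tilde v=e^{i\phi\sigma}ve^{-i\phi\sigma}$. By Lemma~\ref{l.basic}(3), the function
\[ N:=\tilde Me^{i\Phi\sigma}M^{-1}e^{-i\Phi\sigma} \]
is therefore continuous across $\R$, bounded, and tends to $I$ at infinity. Off $\R$ it satisfies
\[ \db N=NW,\qquad W:=i\,\db\Phi\;e^{i\Phi\sigma}(S-\sigma)e^{-i\Phi\sigma}. \]
By \eqref{weyl} and \eqref{dbarPhi} we have $|W|\lesssim\delta\rho$. Since $N$ is continuous and $\rho$ is locally integrable, the equation holds in the sense of distributions on $\C$. By (a), $N=I+\cK(NW)$. If $K$ is large, this gives first $\|N\|_\infty\lesssim1$ and then $|N-I|\lesssim\delta\rho^*$. By \eqref{rho},
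\begin{equation}\label{quadratic}
\|(N-I)W\|_{L^1(\C)}\lesssim\delta^2 .
\end{equation}

The entry $W_{12}$ need not be integrable, so we subtract its linear part. Let $\mu$ be as in Lemma~\ref{l.weyl}, let $\tilde\mu$ be the Cauchy integral of $e^{i\phi}\widehat{q^\ell}$, and put $N_0:=\tilde\mu-e^{i\Phi}\mu$. This function is continuous on $\C$ and tends to $0$ at infinity, and $\db N_0=-i\,\db\Phi\,e^{i\Phi}\mu$. Hence
\begin{align*}
\db(N_{12}-N_0)&=((N-I)W)_{12}+i\,\db\Phi\,e^{i\Phi}(S_{12}+\mu),\\
\db(N_{11}-1)&=((N-I)W)_{11}+i\,\db\Phi\,(S_{11}-\tfrac12).
\end{align*}
By \eqref{weyl} and \eqref{dbarPhi}, the last term on each line is $O(\delta\rho/(1+|y|))$. By \eqref{rho} and \eqref{quadratic}, both right sides have $L^1$ norm $O(\delta)$.

It remains to identify the residues. Nontangentially and modulo $o(|z|^{-1})$, we have
\[ N=I+\frac iz\big(\tilde R-e^{i\Phi\sigma}Re^{-i\Phi\sigma}\big),\qquad N_0=\frac iz\big(e^{i\phi(D)}q^\ell(0)-e^{i\Phi}q^\ell(0)\big). \]
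Since $R_{12}=q(0)=q^\ell(0)$, the terms containing $\Phi$ cancel in $N_{12}-N_0$. We obtain, again modulo $o(|z|^{-1})$,
\[ N_{12}-N_0=\frac iz\big(\tilde R_{12}-e^{i\phi(D)}q^\ell(0)\big),\qquad N_{11}-1=\frac iz\big(\tilde R_{11}-R_{11}\big). \]
The lemma now follows from (b).
\end{proof}

\subsection{Main decomposition}\label{ss.decomp}

We first prove \eqref{main} for Schwartz $r$ and every $x$. By \eqref{symm} and the dilation invariance of \eqref{mikhlin} and \eqref{winding}, we may assume that
\[ x=0,\qquad\ell=K_1A^2,\qquad\phi(1)=0, \]
where $K_1$ is a large constant depending only on $\alpha$. The kernel bound \eqref{kernel} and \eqref{admissible} give $|T_\ell q(0)-e^{i\phi(D)}q^\ell(0)|\lesssim A^2/\ell$. It is therefore enough to show that
\begin{equation}\label{goal}
\big|Q[e^{i\phi}r](0)-e^{i\phi(D)}q^\ell(0)\big|\lesssim A .
\end{equation}

Let $\eta:\R\to[0,1]$ be smooth, even, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. We split
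\[ \phi=\phi_0+\psi,\qquad\psi:=(\phi-c)\eta,\qquad c:=\int\phi\eta\Big/\int\eta . \]
Since $|\phi(\xi)|\le A(1+|\log|\xi||)$, we have $|c|\lesssim A$. Thus $\phi_0$ satisfies \eqref{regular} with $\Lambda=1$ and constant $O(A)$. The singular part $\psi$ is supported in $[-2,2]$, has integral zero, and satisfies
\[ |\psi(s)|\lesssim A(1+|\log|s||),\qquad|\psi'(s)|\lesssim A/|s|,\qquad|\psi(s)-\psi(-s)|\le A . \]
Let
\[ \theta(\xi):=\frac1\pi\,\mathrm{p.v.}\!\int\frac{\psi(s)}{s-\xi}\,ds, \]
so that $\theta+i\psi\in H^2_+$. We claim that there is a positive integer $n\lesssim A$ with
\begin{equation}\label{majorant}
|\theta(\xi)|\le\beta(\xi):=n\log(1+\xi^{-2}).
\end{equation}
For $|\xi|\ge4$, the vanishing integral gives $|\theta|\lesssim A\xi^{-2}$. For $|\xi|<4$ we need the bound $O(A(1+|\log|\xi||))$. The region $|s-\xi|<|\xi|/2$ contributes $O(A)$, by the bound on $\psi'$. The rest of $|s|<2|\xi|$ is handled by the bound on $\psi$. On $|s|>2|\xi|$ we write $(s-\xi)^{-1}=s^{-1}+O(|\xi|s^{-2})$. The error term is again handled by the bound on $\psi$. The main term is
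\[ \int_{2|\xi|}^\infty\frac{\psi(s)-\psi(-s)}s\,ds=O\big(A(1+|\log|\xi||)\big). \]
This proves \eqref{majorant}. The last estimate is the essential use of the winding condition.

The majorant $\beta$ has an explicit conjugate:
\[ \beta+i\omega:=2n\log(1+i/\xi)\in H^2_+,\qquad\omega=n\pi\sgn\xi-2n\arctan\xi,\qquad\int\beta=2\pi n . \]
The phase $\omega$ jumps at the origin, but the jump is a multiple of $2\pi$. Hence $e^{i\omega}=e^{i\omega_0}$ for the smooth phase $\omega_0:=n\pi-2n\arctan\xi$. Define
\[ r_\pm:=e^{i(\phi_0\pm\omega_0)}r,\qquad\text{so that}\qquad e^{i\phi}r=e^{i(\omega+\psi)}r_-,\qquad r_+=e^{i(\omega-\psi)}e^{i\phi}r . \]
By \eqref{majorant}, the functions $\beta\pm\theta$ are nonnegative and integrable. Lemma~\ref{l.compare} therefore gives, at $x=0$,
\begin{align*}
\big|Q[e^{i\phi}r]-Q[r_-]\big|&\le E[e^{i\phi}r]-E[r_-]+\frac1{2\pi}\int(\beta+\theta),\\
0&\le E[r_+]-E[e^{i\phi}r]+\frac1{2\pi}\int(\beta-\theta).
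\end{align*}
When these are added, the unknown quantity $E[e^{i\phi}r]$ drops out:
\[ \big|Q[e^{i\phi}r]-Q[r_-]\big|\le E[r_+]-E[r_-]+2n . \]
The phases $\phi_0\pm\omega_0$ satisfy \eqref{regular} with $\Lambda=1$ and constant $O(A)$. If $K_1$ is large, Lemma~\ref{l.dbar} applies to both. It gives $E[r_\pm]=E[r]+O(1)$ and $Q[r_-]=e^{i(\phi_0-\omega_0)(D)}q^\ell(0)+O(1)$. Thus
\[ \big|Q[e^{i\phi}r](0)-e^{i(\phi_0-\omega_0)(D)}q^\ell(0)\big|\lesssim A . \]

What is left is linear. The symbol $e^{i\phi}-e^{i\phi_0}$ is bounded and supported in $[-2,2]$, and $\|q^\ell\|_1\le1$, so it contributes $O(1)$. The symbol $a:=e^{i\phi_0}(e^{-i\omega_0}-1)$ satisfies $|a|\lesssim A(1+|\xi|)^{-1}$ and $|a'|\lesssim A^2(1+|\xi|)^{-2}$. Splitting its Fourier integral at $|\xi|=1/|s|$ and integrating the tail by parts shows that its kernel is $O(A^2|s|^{-1/2})$. By \eqref{admissible},
\[ |a(D)q^\ell(0)|\lesssim A^2\int_{-\ell}^\ell|q(s)||s|^{-1/2}\,ds\lesssim A^2\ell^{-1/2}\lesssim A . \]
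This proves \eqref{goal}.

Now let $r\in\cR$ be arbitrary. Choose Schwartz functions $r_j\to r$ in $L^2$ with $\|r_j\|_\infty\le\|r\|_\infty$, and put $q_j=Q[r_j]$. By \eqref{defQ} and Lemma~\ref{l.basic}(1), we have $q_j\to q$ and $(q_j)_\phi\to q_\phi$ in $L^2_{\rm loc}$. The operators $\cM$ and $T_*$ are bounded on $L^2$. After passing to a subsequence, we therefore have for almost every $x$ and every positive integer $L$,
\[ (q_j)_\phi(x)\to q_\phi(x),\qquad(\cM+T_*)\big((q_j-q)\ind_{[-L,L]}\big)(x)\to0 . \]
If $\ell$ is admissible for $q$ at such a point, then $\ell/2$ is admissible for $q_j$ when $j$ is large. In the limit we get $|q_\phi(x)-T_{\ell/2}q(x)|\lesssim A^3/\ell$. Finally $|T_\ell q(x)-T_{\ell/2}q(x)|\lesssim A^2/\ell$ by \eqref{kernel}. This proves \eqref{main}, and the choice $\ell=(2\cM q(x))^{-1}$ completes the proof of Theorem~\ref{t.pointwise}.

The upper bounds in Theorem~\ref{t.norm} follow from Theorem~\ref{t.pointwise} and the corresponding bounds for $\cM$ and $T_*$ (Section~\ref{s.appendix}). The lower bound is the upper bound for the phase $-\phi$ and the reflection coefficient $e^{i\phi}r$.

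The first three estimates of Theorem~\ref{t.hilbert} are the case $\phi=-\frac\pi2\sgn\xi$. For the third one we take $\ell=\dist(x,\supp q)$, so that $T_\ell q(x)=0$. To prove \eqref{carleson}, note that $Q[\sgn(\xi-N)r](x)$ is continuous in $N$ when $r\in L^1$, so we may restrict to rational $N$. Since modulation does not change $\cM q$, Theorem~\ref{t.pointwise} and \eqref{symm} give
\[ \sup_N\big|Q[\sgn(\xi-N)r](x)\big|\le\sup_{N,\ell}\Big|\frac1\pi\,\mathrm{p.v.}\!\int_{|s|<\ell}e^{iNs}q(x-s)\,\frac{ds}s\Big|+C\cM q(x) \]
almost everywhere. The first term on the right is bounded on $L^p$, by the Carleson--Hunt theorem \cite{carleson,hunt} and Cotlar's inequality.

\section{Necessity of the winding condition}\label{s.necessary}

One direction of Theorem~\ref{t.necessary} is contained in Theorem~\ref{t.norm}. For the other, we show that a phase with large winding disperses high frequency waves which ride on a constant background.

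\subsection{Darboux transformations of periodic potentials}

Let $\kappa\in\R\setminus\{0\}$, and let $q$ be real, bounded and continuous. Consider
\begin{equation}\label{darboux}
u'+\kappa\sinh u=2q,\qquad\cB_\kappa q:=q-\kappa\sinh u .
\end{equation}
A solution $u$ on all of $\R$ must satisfy $|\kappa\sinh u|\le2\|q\|_\infty$, since otherwise it blows up in finite time in one direction. Such a solution is obtained as a limit of the solutions vanishing at $-L\sgn\kappa$, as $L\to\infty$. Since $\sinh'\ge1$, global solutions for two potentials satisfy
\begin{equation}\label{local}
|u_1-u_2|(x)\le2\int e^{-|\kappa||x-s|}|q_1-q_2|(s)\,ds .
\end{equation}
In particular $u$ is unique. So $\cB_\kappa$ is well defined, preserves periodicity, and satisfies $\|\cB_\kappa q\|_\infty\le3\|q\|_\infty$. Also $\cB_{-\kappa}\cB_\kappa q=q$, because the same $u$ serves for both steps.

The following identification is the classical dressing formula, see for instance \cite{tu}. We verify it in our normalization.

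\begin{lemma}\label{l.darboux}
If $q=Q[r]$ is real and Schwartz, then $\cB_\kappa q=Q[b_\kappa r]$, where
\[ b_\kappa(\xi):=\frac{\xi+i\kappa}{\xi-i\kappa}=-e^{-2i\arctan(\xi/\kappa)} . \]
\end{lemma}

\begin{proof}
Let $g=g(x,i\kappa)$ be the Weyl function in \eqref{riccati}. It is real, because \eqref{zs} is a real system at $z=i\kappa$ and the decaying solution is unique up to a scalar. Let
\[ P:=\begin{pmatrix}1&g\\ g&1\end{pmatrix},\qquad B:=\kappa P\sigma_3P^{-1},\qquad\tilde M:=(z+iB)\,M\,(z+i\kappa\sigma_3)^{-1}. \]
The columns of $P$ are proportional to the first column of $M(-i\kappa)$ and the second column of $M(i\kappa)$. Hence $\tilde M$ has no poles, and it solves \eqref{rhp} for $b_\kappa r$. Expanding at infinity gives $Q[b_\kappa r]=q+B_{12}=q-2\kappa g/(1-g^2)$. The substitution $g=\tanh(u/2)$ turns this formula and \eqref{riccati} into \eqref{darboux}.
\end{proof}

Let $\mathcal C$ be the space of real continuous $2\pi$-periodic functions of mean zero, with the supremum norm. The antiderivative $\partial^{-1}$ is a bounded operator on $\mathcal C$.

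\begin{lemma}\label{l.periodic}
Fix $w\in\mathcal C$, $\tau>0$, $C_0>0$ and $s\in\{1,-1\}$. For a positive integer $n$ let $\epsilon:=\tau/(4n)$. Suppose that finitely many numbers $\kappa_j$ satisfy
\[ 0<|\kappa_j|\le\epsilon,\qquad\sum_j|\kappa_j|\le C_0\epsilon,\qquad\sum_j\sgn\kappa_j=sn . \]
Then, for a suitable order of the factors,
\[ \Big(\prod_j\cB_{\kappa_j}\Big)\big(\epsilon(1+w)\big)=\epsilon\big((-1)^n+e^{-s\tau\partial^{-1}}w+o(1)\big) \]
as $n\to\infty$, uniformly in $x$ and in the choice of the $\kappa_j$.
\end{lemma}

\begin{proof}
We first analyze one step. Let $q=a+\epsilon w_1$, where $a=\pm\epsilon$ and $w_1$ lies in a fixed ball of $\mathcal C$. Constants may depend on this ball. Let $0<|\kappa|\le\epsilon$. By \eqref{darboux}, the periodic function $V:=\kappa\sinh u$ has mean $2a$ and size $O(\epsilon)$. Write $V=2a+\epsilon h$, with $h\in\mathcal C$ and $h=O(1)$. Then
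\[ \cB_\kappa q=-a+\epsilon(w_1-h),\qquad h'=\sgn(\kappa)\sqrt{\kappa^2+V^2}\,(2w_1-h). \]
The second equation shows that $h=O(\epsilon)$. Hence $\sqrt{\kappa^2+V^2}=2\epsilon+O(|\kappa|+\epsilon^2)$, and
\begin{equation}\label{step}
h=4\epsilon\sgn(\kappa)\,\partial^{-1}w_1+O(|\kappa|+\epsilon^2).
\end{equation}
Now take a second pair $(\tilde\kappa,\tilde w_1)$ with $\kappa\tilde\kappa>0$ and the same $a$. Subtracting the two equations gives
\[ \|h-\tilde h\|\lesssim|\kappa-\tilde\kappa|+\epsilon\|w_1-\tilde w_1\|+\epsilon\|h-\tilde h\|, \]
and the last term can be absorbed when $\epsilon$ is small.

If $\kappa\kappa'<0$, we use this estimate to compare $\cB_{\kappa'}\cB_\kappa$ with $\cB_{\kappa'}\cB_{-\kappa'}$, which is the identity. It follows that $\cB_{\kappa'}\cB_\kappa$ preserves $a$ and changes $w_1$ by $O(|\kappa|+|\kappa'|)$.

We first apply as many pairs of opposite sign as possible. Together they change $w$ by $O(\epsilon)$. There remain $n$ factors of sign $s$. By \eqref{step}, they perform $n$ steps of length $4\epsilon=\tau/n$ of Euler's method for $\partial_tw=-s\,\partial^{-1}w$, with errors whose sum is $O(\epsilon)$. By the discrete Gronwall inequality, the iterates stay in a fixed ball and the last one converges to $e^{-s\tau\partial^{-1}}w$.
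\end{proof}

\subsection{Proof of Theorem \ref{t.necessary}}

In this subsection constants may depend on $\phi$ and $p$. Suppose that $\nu(\xi):=\phi(\xi)-\phi(-\xi)$ is unbounded and yet $\|q_\phi\|_p\lesssim\|q\|_p$ for all Schwartz $q$.

We first replace $e^{i\phi}$ by a product of the factors $b_\kappa$. For $j\ge0$ let $n_j$ be an integer nearest to $\nu(2^j)/2\pi$, and let $n_{-1}=0$. The sequence $n_j$ is unbounded, while $e_j:=n_j-n_{j-1}$ is bounded by \eqref{mikhlin}. Put
\[ \vartheta_j(\xi):=2e_j\arctan(2^{-j}\xi),\qquad\vartheta:=\sum_{j\ge0}\vartheta_j . \]
Any sum of distinct $\vartheta_j$ with $j\ge k$ satisfies \eqref{regular} with $\Lambda=2^k$ and a uniform constant. All its derivatives are bounded, so it preserves the Schwartz class. For such a phase $\psi$ we write $\bT_\psi q:=q_\psi$. We have $\vartheta(\xi)-\vartheta(-\xi)=2\pi n_k+O(1)$ for $2^k\le\xi\le2^{k+1}$, and $\vartheta$ is bounded on $[-1,1]$. Hence $\vartheta-\phi$ is a Mikhlin phase of bounded winding. Theorem~\ref{t.norm}, applied to $e^{i\phi}r$, gives
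\[ \|\bT_\vartheta q\|_p\lesssim\|q_\phi\|_p\lesssim\|q\|_p . \]

Next we discard the factors at high frequency. Fix integers $J\ge2$ and $k\ge0$, and let $k':=k+\lceil\log_2J\rceil+C_1$, where $C_1$ is a large integer. Split $\vartheta=\vartheta^{\rm lo}+\vartheta^{\rm mid}+\vartheta^{\rm hi}$ according to $j\le k$, $k<j\le k'$ and $j>k'$. Let $q$ be Schwartz with $\|q\|_\infty\le2J2^k$. Lemma~\ref{l.dbar} applies to $-\vartheta^{\rm hi}$ at every $x$, with $\Lambda=2^{k'}$ and $\ell=(2\cM q(x))^{-1}$. Together with Section~\ref{s.appendix} it gives $\|\bT_{-\vartheta^{\rm hi}}q\|_p\lesssim\|q\|_p$. The phase $\vartheta^{\rm mid}$ has winding $O(\log J)$. Since $\bT_{\vartheta^{\rm lo}}=\bT_{-\vartheta^{\rm mid}}\bT_\vartheta\bT_{-\vartheta^{\rm hi}}$, Theorem~\ref{t.norm} yields
\begin{equation}\label{low}
\|\bT_{\vartheta^{\rm lo}}q\|_p\lesssim(\log J)^3\|q\|_p\qquad\text{whenever }\|q\|_\infty\le2J2^k .
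\end{equation}
By Lemma~\ref{l.darboux}, on real potentials $\bT_{\vartheta^{\rm lo}}$ is, up to sign, a composition of maps $\cB_\kappa$ in any order we like. For each $0\le j\le k$ there are $|e_j|$ factors with $\kappa=-2^j\sgn e_j$.

We now pass to periodic potentials. Let $k\to\infty$ along a sequence on which $|n_k|\to\infty$ and $s:=-\sgn n_k$ is constant. Fix $\tau>0$ and a trigonometric polynomial $w\in\mathcal C$ with $\|w\|_\infty\le J$. Put $\epsilon:=\tau/(4|n_k|)$. We apply \eqref{low} to
\[ q(x)=\chi(x/L)\,2^k\big(1+w(2^kx/\epsilon)\big), \]
divide by $L^{1/p}$, and let $L\to\infty$ with $k$ fixed. By \eqref{local}, the effect of the cutoff on the output tends to zero uniformly on $|x|\le L/4$. Thus \eqref{low} holds for the periodic potential, with norms taken over one period. Dilating by $\epsilon2^{-k}$ turns this potential into $\epsilon(1+w)$ and the parameters into $\pm\epsilon2^{j-k}$. Lemma~\ref{l.periodic} then applies, and letting $k\to\infty$ gives
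\begin{equation}\label{absurd}
\|e^{-s\tau\partial^{-1}}w\|_{L^p(0,2\pi)}\lesssim(\log J)^3\big(1+\|w\|_{L^p(0,2\pi)}\big),
\end{equation}
with a constant independent of $\tau$, $J$ and $w$.

This linear inequality is false. Take $\tau=N^3/J$ for a large integer $N$, and let
\[ w=\operatorname{Re}\big(e^{iNx}F\big),\qquad F:=\sum_{j=0}^{J-1}c_je^{ijx},\qquad F^\sharp:=\sum_{j=0}^{J-1}c_je^{isj^2/J}e^{ijx},\qquad|c_j|=1 . \]
The operator in \eqref{absurd} multiplies $e^{i(N+j)x}$ by $e^{is\tau/(N+j)}$, and
\[ \frac\tau{N+j}=\frac{N^2}J-\frac{Nj}J+\frac{j^2}J+O\Big(\frac{J^2}N\Big). \]
The first two terms produce only a rotation and a translation of $F$. Letting $N\to\infty$, we obtain $\|F^\sharp\|_p\lesssim(\log J)^3(1+\|F\|_p)$.

The Dirichlet kernel $\sum_{j<J}e^{ijx}$ has $L^p$ norm comparable to $J^{1-1/p}$. The sums $\sum_{j<J}e^{\pm ij^2/J}e^{ijx}$ are uniformly $O(J^{1/2})$, by van der Corput's second derivative test \cite[Ch.~V, \S4]{zygmund}. By Parseval's identity, their $L^p$ norms are therefore comparable to $J^{1/2}$. Choose $c_j=1$ if $p<2$, and $c_j=e^{-isj^2/J}$ if $p>2$. In both cases we get $J^{|1/2-1/p|}\lesssim(\log J)^3$, which fails for large $J$. This proves Theorem~\ref{t.necessary}.

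\section{Appendix on the linear operators $T_\ell$}\label{s.appendix}

Let $\phi$ satisfy \eqref{mikhlin}, and write $e^{i\phi}=\sum_jm_j$ using a smooth dyadic partition of unity. The functions $m_j(2^j\cdot)$ are supported in a fixed annulus and have $C^{1,\alpha}$ norm $O(A^2)$. The kernel $k_j$ of $m_j(D)$ therefore satisfies
\[ |k_j(s)|+2^{-j}|k_j'(s)|\lesssim A^22^j(1+2^j|s|)^{-1-\alpha}. \]
Summing in $j$ shows that, away from the origin, the kernel $k$ of $e^{i\phi(D)}$ obeys
\begin{equation}\label{kernel}
|k(s)|\lesssim\frac{A^2}{|s|},\qquad|k(s)-k(s')|\lesssim\frac{A^2|s-s'|^{\alpha/2}}{|s|^{1+\alpha/2}}\quad\text{for }|s-s'|\le\frac{|s|}2 .
\end{equation}
So $e^{i\phi(D)}$ is a Calder\'on--Zygmund operator with constant $O(A^2)$. For $q\in L^2$, the precise meaning of $T_\ell$ is
\[ T_\ell q(x)=e^{i\phi(D)}q(x)-\int_{|s|>\ell}k(s)q(x-s)\,ds . \]
This is defined for all $\ell$ outside a single null set. It depends only on the values of $q$ in $(x-\ell,x+\ell)$, so the definition extends to $q\in L^2_{\rm loc}$. By the standard theory of maximal truncations \cite[Chs.~5 and 7]{duo}, $T_*$ is of weak type $(1,1)$ and is bounded on $L^p(w)$ for $1<p<\infty$ and $w\in A_p$, with norms $O(A^2)$ and $O_{p,w}(A^2)$ respectively.

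\end{document}
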